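\documentclass[a4paper]{article}

\usepackage[utf8]{inputenc}
\usepackage{amsmath,amsthm,amssymb}
\usepackage{mathrsfs}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\Av}{Av}
\renewcommand{\Re}{\operatorname{Re}}
\newcommand{\db}{\overline{\partial}}
\newcommand{\abs}[1]{\lvert #1 \rvert}
\newcommand{\norm}[1]{\lVert #1 \rVert}
\newcommand{\pair}[2]{\langle #1, #2 \rangle}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\E}{\mathcal{E}}
\newcommand{\CD}{\mathcal{C}}
\newcommand{\loc}{\mathrm{loc}}
\newcommand{\lo}{\mathrm{lo}}
\newcommand{\hi}{\mathrm{hi}}

\title{The inverse boundary value problem in 2D with $L\log L$ and distributional potentials}
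\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We show that boundary measurements determine the potential of a planar Schr\"odinger operator whenever its quadratic form is sectorial and closable. This covers complex potentials in $L\log L$ or in $H^{-s}$, $s<1$, and all real potentials in $L^1+H^{-1}$ for which the operator is bounded below. We also show that uniqueness fails in $L(\log L)^\alpha$ for every $0\le\alpha<1$.
\end{abstract}

\section{Introduction}

Let $\Omega\subset\R^2$ be a bounded Lipschitz domain and consider the equation $\Delta u+qu=0$ in $\Omega$. When its Dirichlet problem is uniquely solvable, the boundary measurements are described by the Dirichlet--Neumann map $\Lambda_q:u|_{\partial\Omega}\mapsto\partial_\nu u|_{\partial\Omega}$. We ask how singular the potentials may be in the implication
\begin{equation}\label{question}
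\Lambda_{q_1}=\Lambda_{q_2}\ \Rightarrow\ q_1=q_2 .
\end{equation}
We prove it, in terms of Cauchy data, for all distributions $q$ for which $-\Delta-q$ is defined by a closable sectorial form. In particular \eqref{question} holds for complex potentials in $L\log L(\Omega)$. A counterexample shows that the power of the logarithm cannot be lowered.

For general potentials the first proof of \eqref{question} is due to Bukhgeim \cite{Buk}, who introduced complex geometrical optics (CGO) solutions with quadratic phase. His method was extended to $L^p$, $p>2$, in \cite{IY,BIY}. Bl{\aa}sten, Tzou and Wang \cite{BTW} reached $p>4/3$ and asked about $1<p\le4/3$. That range was recently settled by C\^arstea and Wang \cite{CW}, using quadratic phases, and independently by Feizmohammadi \cite{Fei}. To our knowledge these are the strongest earlier results for general potentials. The closest to our work is \cite{Fei}, which shows that linear phases of large frequency suffice. Its proof combines the $\db$-equation in the frequency with a similarity principle and a vector-valued unique continuation theorem.

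We also use linear phases of large frequency, but in a different way. Let $u_k^+\sim e^{kz}$ and $u_k^-\sim e^{\bar k\bar z}$ be the CGO solutions. Integrating the derivative of the Faddeev Green operator of $\Delta+q$ around a large circle $k=\tau e^{i\theta}$ gives
\begin{equation}\label{introIdentity}
\int_0^{2\pi}\big(u_k^+(x)u_{-k}^+(y)-u_k^-(x)u_{-k}^-(y)\big)\,d\theta=0 .
\end{equation}
For fixed $y$ this is a linear relation among solutions in $x$, and such relations can be read off from Cauchy data. So if $q_1$ and $q_2$ have the same data, \eqref{introIdentity} stays true with the solutions for $q_1$ in $x$ and those for $q_2$ in $y$. We differentiate in $x$, put $y=x$ and let $\tau\to\infty$. The result is $q_1=q_2$. Only weak averaged bounds on the remainders are needed, with no rate of decay beyond scaling. This is what lets us reach the endpoint.

Several ingredients come from elsewhere. Differentiation of Faddeev's Green function in $k$, and the determination of the CGO solutions outside $\Omega$ by the data, are basic to the $\db$-method; see Nachman \cite{Nac}. Formula \eqref{introIdentity} has the shape of the bilinear identities of soliton theory \cite{DJKM}. Norms weighted by the conjugated symbol, and averaging in $k$, are due to Haberman and Tataru \cite{HT}. Our description of semibounded forms follows Jaye, Maz'ya and Verbitsky \cite{JMV}. Very rough coefficients were treated earlier for the conductivity equation \cite{AP,NRT}. The potentials $-\Delta\sqrt\gamma/\sqrt\gamma$ with $\log\gamma\in H^1_0(\Omega)$, which correspond to the conductivities of Nachman, Regev and Tataru \cite{NRT}, belong to our class.

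The counterexample is related to unique continuation, which fails in the plane for $L^1$ potentials by a theorem of Kenig and Nadirashvili \cite{KN}. We construct an integrable potential for which the Dirichlet problem is uniquely solvable and \emph{every} solution vanishes on a fixed disc. Greenleaf, Lassas and Uhlmann \cite{GLU} used a repulsive barrier to hide a region, but their barrier is not integrable. Ours consists of narrow attractive wells, like those that approximate point interactions \cite{AGHH}, tuned so that they act repulsively. We do not know whether \eqref{question} holds under the sole assumption that each $\Delta+q_j:H^1_0(\Omega)\to H^{-1}(\Omega)$ is an isomorphism.

\section{Main results}

A \emph{potential} is a complex distribution $q$ on $\R^2$ supported in $\overline\Omega$. Potentials given as functions on $\Omega$ are extended by zero. All pairings are bilinear, and function spaces are over $\R^2$ unless a domain is shown. Put
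\[
\E(u,v)=\int\nabla u\cdot\nabla v\,dx-\pair{q}{uv},\qquad u,v\in C_0^\infty .
\]

\begin{definition}\label{admissibleDef}
The potential $q$ is \emph{sectorial} if for some $C_0\ge1$ the quantity
\[
\norm u_V^2=\Re\E(u,\bar u)+C_0\norm u_2^2
\]
satisfies $\norm u_2^2\le\norm u_V^2$ and $\abs{\E(u,\bar u)}\le C_0\norm u_V^2$ for all $u\in C_0^\infty$. It is \emph{admissible} if moreover the form is closable: every $\norm\cdot_V$-Cauchy sequence of test functions that tends to zero in $L^2$ tends to zero in $\norm\cdot_V$. The completion of $C_0^\infty$ in $\norm\cdot_V$ is then a Hilbert space $V\subset L^2$, the \emph{energy space}.
\end{definition}

These are the standard conditions for defining an operator by its form \cite[Chapter VI]{Kato}. A real $q$ is sectorial exactly when $-\Delta-q$ is bounded below on $C_0^\infty$. In Section \ref{notationSection} we shall see that $V\subset W^{1,s}_\loc$ for $s<2$, and that multiplication by $q$ extends continuously from $C_0^\infty$ to a map $V\to\mathscr D'$. So we can define the set of Cauchy data
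\[
\CD_q=\{(u|_{\partial\Omega},\partial_\nu u): u\in V,\ (\Delta+q)u=0\text{ in }\Omega\},
\]
where $\pair{\partial_\nu u}{\varphi}=\int_\Omega\nabla u\cdot\nabla\varphi\,dx-\pair{qu}{\varphi}$ for $\varphi\in C_0^\infty(\R^2)$.

\begin{theorem}\label{uniquenessThm}
Let $q_1$ and $q_2$ be admissible potentials. If $\CD_{q_1}=\CD_{q_2}$, then $q_1=q_2$.
\end{theorem}

We write $q\in L(\log L)^\alpha$ when $\int\abs q\log^\alpha(2+\abs q)\,dx<\infty$.

\begin{corollary}\label{classes}
Equality of the Cauchy data implies $q_1=q_2$ if each of the two potentials is of one of the following types:
\begin{enumerate}
\item[(i)] $q\in L\log L(\Omega)$, or $q\in H^{-s}$ for some $s<1$;
\item[(ii)] $\abs{\pair{q}{\abs u^2}}\le\beta\norm{\nabla u}_2^2+C\norm u_2^2$ on $C_0^\infty$ for some $\beta<1$;
\item[(iii)] $q\in L^1+H^{-1}$ is real and $-\Delta-q$ is bounded below on $C_0^\infty$.
\end{enumerate}
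Type (iii) includes every real $q\in L^1(\Omega)$ whose positive part is in $L\log L$. For types (i) and (ii) we have $V=H^1$, and if $0$ is not a Dirichlet eigenvalue then $\CD_q$ is the graph of $\Lambda_q:H^{1/2}(\partial\Omega)\to H^{-1/2}(\partial\Omega)$.
\end{corollary}

\begin{theorem}\label{counterThm}
There are a disc $D\subset\Omega$ and a function $q\ge0$, compactly supported in $\Omega$, with the following properties.
\begin{enumerate}
\item[(a)] $q\in L(\log L)^\alpha$ for all $0\le\alpha<1$.
\item[(b)] For every $\beta>1$ we have $\int q\abs u^2\le\beta\norm{\nabla u}_{L^2(\Omega)}^2+C_\beta\norm u_{L^2(\Omega)}^2$ on $H^1(\Omega)$.
\item[(c)] Let $W\le0$ be bounded and vanish outside $D$. For each $f\in H^{1/2}(\partial\Omega)$ the equation $(\Delta+q+W)u=0$ has exactly one solution $u\in H^1(\Omega)$ with trace $f$. It satisfies $\norm u_{H^1(\Omega)}\le C\norm f_{H^{1/2}(\partial\Omega)}$, vanishes in $D$ and does not depend on $W$. In particular $\Lambda_{q+W}=\Lambda_q$.
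\end{enumerate}
\end{theorem}

Thus \eqref{question} holds in $L(\log L)^\alpha$ if and only if $\alpha\ge1$, and the threshold $1$ in (ii) cannot be raised. Regarding (iii), note that in the example $-\Delta-tq$ is bounded below for every $t<1$.

The following conventions are in force through Section \ref{proofSection}. Potentials are admissible, and $\chi\in C_0^\infty$ equals $1$ near $\overline\Omega$. The space $V_\loc$ consists of those $u$ with $\zeta u\in V$ for all $\zeta\in C_0^\infty$, and carries the seminorms $\norm{\zeta u}_V$. We write $z=x_1+ix_2$, $\partial=(\partial_1-i\partial_2)/2$ and $\db=(\partial_1+i\partial_2)/2$. For $k=\tau e^{i\theta}$ with $\tau\ge1$ we put
\[
e_k^+=e^{kz},\qquad e_k^-=e^{\bar k\bar z}.
\]
The mean over $R\le\abs k\le2R$ with respect to area is denoted by $\Av_R$. Constants may depend on $q$ but not on $k$. Our last theorem provides the CGO solutions.

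\begin{theorem}\label{CGOThm}
There is $\tau_0$ such that for $\abs k\ge\tau_0$ and either sign, the equation $(\Delta+q)u=0$ in $\R^2$ has exactly one solution in $V_\loc$ of the form
\[
u_k^\pm=e_k^\pm(1+r_k^\pm),\qquad r_k^\pm\in L^4 .
\]
It depends continuously on $k$ in $V_\loc$. For every compact set $K$ and $\eta\in C_0^\infty$,
\begin{equation}\label{remainder}
\lim_{R\to\infty}\Av_R\Big(\tau\norm{r_k^\pm}_{L^4(K)}^2+\tau^{-1}\norm{\nabla r_k^\pm}_{L^{4/3}(K)}^2+\abs{\pair{qr_k^\pm}{\eta}}\Big)=0 .
\end{equation}
\end{theorem}

\section{Notation and setup for the CGO solutions}\label{notationSection}

This section introduces the spaces and operators used in the construction. The norm of $V$ is invariant under complex conjugation, and by polarization $\E$ extends to a bounded form on $V$. The other facts we need about $V$ are listed next and proved in Section \ref{energySection}.

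\begin{lemma}\label{energyLemma}
The energy space has the following properties.
\begin{enumerate}
\item[(a)] $H^2\subset V$, and $\norm u_V\le C(\norm u_{H^1}+\norm u_\infty)$ for $u\in H^2$.
\item[(b)] If $a$ is smooth, $a$ and $\nabla a$ are bounded, and $v\in V$, then $av\in V$ and
$\norm{av}_V\le C(\norm a_\infty\norm v_V+\norm{\nabla a}_\infty\norm v_2)$.
\item[(c)] $V$ embeds continuously in $L^r$, $2\le r<\infty$, and in $W^{1,s}_\loc$, $1\le s<2$.
\item[(d)] There is $C_1$ such that, if $v\in V$ and $\hat v=0$ for $\abs\xi<\lambda$, then
$\lambda\norm v_2+\lambda^{1/2}\norm v_4\le C_1\norm v_V$.
\item[(e)] $\abs{\int(u\nabla v-v\nabla u)\,dx}\le C(\norm u_V\norm v_2+\norm u_2\norm v_V)$ for $u,v\in C_0^\infty$.
\end{enumerate}
\end{lemma}

The dual $V^*$ is a space of distributions. Its compactly supported elements form a space $V_c^*$ that acts on $V_\loc$. Since $V$ is reflexive and injects into $L^2$, test functions are dense in $V^*$. Hence for each $\ell\in V^*$ and $\delta>0$,
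\begin{equation}\label{small}
\abs{\pair\ell f}\le\delta\norm f_V+C_{\ell,\delta}\norm f_2,\qquad f\in V .
\end{equation}
The formula $\pair qf=-\int f\Delta\chi-\E(\chi,f)$ shows that $q\in V_c^*$. For $u\in V_\loc$ we define $qu$ by $\pair{qu}\varphi=\pair q{\varphi u}$. This is a distribution supported in $\overline\Omega$ that depends continuously on $u$. By Lemma \ref{energyLemma}(b), the map $h\mapsto qh$ is continuous from $C^\infty$ to $V^*$.

\begin{definition}
Define $\rho,\rho^\perp\in\R^2$ by $kz=\rho\cdot x+i\rho^\perp\cdot x$, and put
\[
\omega_k=e^{i\rho^\perp\cdot x},\qquad P_k=-e^{-\rho\cdot x}\Delta e^{\rho\cdot x}.
\]
For test functions $u,v$ let
\begin{equation}\label{conjForm}
\begin{split}
\E_k(u,v)&=\int(P_ku)v\,dx-\pair q{uv}\\
&=\E(u,v)+\rho\cdot\int(u\nabla v-v\nabla u)\,dx-\tau^2\int uv\,dx .
\end{split}
\end{equation}
\end{definition}

By Lemma \ref{energyLemma}(e), $\E_k$ extends continuously to $V$, and $\E_k(u,v)=\E_{-k}(v,u)$. By density and parts (a) and (b), the first line of \eqref{conjForm} remains valid when $v\in V$ and $u$ lies in $H^m$ for all $m$. The vectors $\rho,\rho^\perp$ are orthogonal and have length $\tau$. The symbol of $P_k$ is $p_k(\xi)=\abs\xi^2-\tau^2-2i\rho\cdot\xi$, so
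\begin{equation}\label{symbol}
\abs{p_k(\xi)}=\abs{\xi-\rho^\perp}\,\abs{\xi+\rho^\perp}.
\end{equation}

We use the unitary Fourier transform. At low frequencies we measure functions as in \cite{HT}, and at high frequencies by their energy.

\begin{definition}\label{XDef}
Fix $M\ge2$ with $M^2\ge2(C_0+1)C_1^2$. Let $X_k^\lo$ be the space of those $u$ for which $\hat u$ is an integrable function supported in $\abs\xi\le M\tau$ and
\[
\norm u_k^2=\int\abs{p_k}\abs{\hat u}^2\,d\xi<\infty .
\]
Let $X_k^\hi=\{v\in V:\hat v=0\text{ for }\abs\xi<M\tau\}$, with $\norm v_k=\norm v_V$. The orthogonal sum of these Hilbert spaces is $X_k$, and we write its elements as $u=u^\lo+u^\hi$.
\end{definition}

Here $X_k^\lo$ is complete because $1/p_k$ is locally integrable. Note that $X_k=X_{-k}$. If $u\in V$, then its low frequency part lies in $H^2\subset V$. Therefore $V$ embeds continuously in $X_k$. The embedding is dense because $X_k^\lo\cap L^2$ is dense in $X_k^\lo$. So $C_0^\infty$ is dense in $X_k$.

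\begin{definition}
A distribution $u$ is \emph{$k$-decaying} if, outside some compact set, $u$ is harmonic and $e^{-\rho\cdot x}u$ belongs to $L^4$.
\end{definition}

The next lemma is classical. A proof is given in Section \ref{faddeevSection}.

\begin{lemma}\label{freeLemma}
A $k$-decaying function that is harmonic in all of $\R^2$ is zero. There are fundamental solutions $G_k$ of $-\Delta$ such that $G_k*F$ is $k$-decaying for every compactly supported distribution $F$. The function $G_k(z)+\frac1{2\pi}\log\abs z$ is smooth in $(k,z)$, and
\begin{equation}\label{freeDerivative}
\partial_\theta G_k=\frac1{4\pi i}(e_k^+-e_k^-).
\end{equation}
\end{lemma}

\section{Estimates for the conjugated form and existence of CGO solutions}

The potential need not be a small perturbation of $P_k$. We show that it is small whenever one of the two arguments has low frequency, and that the whole form is coercive at high frequencies. This yields a Green operator for large $k$. Theorem \ref{CGOThm} is proved at the end of the section.

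\begin{lemma}\label{embeddingLemma}
For $u\in X_k^\lo$ and $v\in X_k^\hi$,
\begin{gather*}
\norm u_\infty+\tau^{-1}\norm{\nabla u}_\infty+\tau^{1/2}\norm u_4+\tau^{-1/2}\norm{\nabla u}_4\le C\norm u_k,\\
\tau\norm v_2+\tau^{1/2}\norm v_4\le C\norm v_k .
\end{gather*}
In particular $X_k\subset L^4\cap V_\loc$ continuously, and $V_c^*\subset X_k^*$.
\end{lemma}

\begin{proof}
By \eqref{symbol} and scaling, $\int_{\abs\xi\le M\tau}\abs{p_k}^{-1}d\xi$ is finite and independent of $k$. Thus $\norm{\hat u}_1\le C\norm u_k$, which bounds $\norm u_\infty$. On the half-plane $\pm\xi\cdot\rho^\perp\ge0$ we have $\abs{p_k}\ge\tau\abs{\xi\mp\rho^\perp}$. Split $\hat u$ accordingly and apply the embedding $\dot H^{1/2}\subset L^4$ to each piece, after multiplying it by $\omega_k^{\mp1}$. This bounds $\norm u_4$. The gradient estimates follow from $\norm{\partial_ju}_k\le M\tau\norm u_k$. The second line is Lemma \ref{energyLemma}(d).
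\end{proof}

\begin{lemma}\label{smallLemma}
There is a function $\varepsilon(\tau)$, tending to zero as $\tau\to\infty$, such that
$\abs{\pair q{u^\lo v}}\le\varepsilon(\tau)\norm u_k\norm v_k$ for all $u,v\in V$.
\end{lemma}

\begin{proof}
Let $\norm u_k=\norm v_k=1$. Lemma \ref{embeddingLemma} and Lemma \ref{energyLemma}(a),(b) give
\begin{align*}
\norm{u^\lo v^\lo}_V&\le C(\norm{u^\lo v^\lo}_{H^1}+\norm{u^\lo v^\lo}_\infty)\le C,\\
\norm{u^\lo v^\hi}_V&\le C(\norm{u^\lo}_\infty\norm{v^\hi}_V+\norm{\nabla u^\lo}_\infty\norm{v^\hi}_2)\le C,
\end{align*}
where the $H^1$ norm is estimated by products of $L^4$ norms. Also $\norm{u^\lo v}_2\le\norm{u^\lo}_4\norm v_4\le C\tau^{-1}$. By \eqref{small}, $\abs{\pair q{u^\lo v}}\le C\delta+C_\delta\tau^{-1}$ for every $\delta>0$.
\end{proof}

\begin{proposition}\label{inverseProp}
The form $\E_k$ extends to a bounded form on $X_k$. There is $\tau_0$ such that, for $\abs k\ge\tau_0$, the operator $P_k-q:X_k\to X_k^*$ that it induces is invertible, with inverse bounded uniformly in $k$.
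\end{proposition}

\begin{proof}
For $u,v\in V$, formula \eqref{conjForm} and the disjointness of the Fourier supports give
\[
\E_k(u,v)=\int p_k(\xi)\widehat{u^\lo}(\xi)\widehat{v^\lo}(-\xi)\,d\xi+\E_k(u^\hi,v^\hi)-\pair q{u^\lo v+v^\lo u^\hi}.
\]
The first term identifies $X_k^\lo$ isometrically with its dual. The second is uniformly bounded on $X_k^\hi$ by Lemmas \ref{energyLemma}(e) and \ref{embeddingLemma}. The term containing $\rho$ in \eqref{conjForm} is imaginary when $v=\bar u$. So for $u\in X_k^\hi$ the choice of $M$ gives
\[
\Re\E_k(u,\bar u)=\norm u_V^2-(C_0+\tau^2)\norm u_2^2\ge\tfrac12\norm u_V^2 .
\]
By the Lax--Milgram theorem the first two terms together define an isomorphism $X_k\to X_k^*$ whose inverse has norm at most $2$. The third term has norm at most $2\varepsilon(\tau)$, so a Neumann series applies for large $\tau$. Finally, by continuity $\E_k(u,\varphi)=\pair{(P_k-q)u}\varphi$ for $u\in X_k$ and $\varphi\in C_0^\infty$. Thus the induced operator is $P_k-q$ in the sense of distributions.
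\end{proof}

From now on $\abs k\ge\tau_0$.

\begin{proposition}\label{greenProp}
For each $f\in V_c^*$ the equation $-(\Delta+q)u=f$ has exactly one $k$-decaying solution $u=S_kf$ in $V_\loc$. Moreover
\begin{align}
\pair g{S_kf}&=\pair f{S_{-k}g},&&f,g\in V_c^*,\label{symmetry}\\
\norm{\zeta S_k(\zeta f)}_V&\le C_{\zeta,T}\norm f_{V^*},&&\zeta\in C_0^\infty,\quad\abs k\le T.\label{localBound}
\end{align}
\end{proposition}

\begin{proof}
Set $S_kf=e^{\rho\cdot x}(P_k-q)^{-1}(e^{-\rho\cdot x}f)$. This is a $k$-decaying solution by Lemma \ref{embeddingLemma}. The identity $\E_k(u,v)=\E_{-k}(v,u)$ gives \eqref{symmetry}. The bound $\norm{\zeta e^{\pm\rho\cdot x}v}_V\le C_{\zeta,T}\norm v_k$ and its dual give \eqref{localBound}.

For uniqueness, let $u\in V_\loc$ be a $k$-decaying solution with $f=0$ and put $v=e^{-\rho\cdot x}u$. By Proposition \ref{inverseProp} it suffices to show that $v\in X_k$. We have $\chi v\in V\subset X_k$. The function $v_1=(1-\chi)v$ is smooth and in $L^4$, and $g=P_kv_1$ is a test function. Define $v_2$ by $\hat v_2=\hat g/p_k$. Its low frequency part is in $X_k^\lo$ and the rest is in $H^2$, so $v_2\in X_k$. Now $e^{\rho\cdot x}(v_1-v_2)$ is $k$-decaying and harmonic in $\R^2$. Hence $v_1=v_2$ by Lemma \ref{freeLemma}.
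\end{proof}

\begin{lemma}\label{resolventLemma}
Let $f\in V_c^*$ and $F=f+qS_kf$. The map $k\mapsto S_kf\in V_\loc$ is continuous. It is differentiable in $\theta$, with
\[
\partial_\theta S_kf=h+S_k(qh),\qquad h=(\partial_\theta G_k)*F .
\]
\end{lemma}

\begin{proof}
Let $u=S_kf$. The distribution $F=-\Delta u$ has compact support, so $u=G_k*F$ by Lemma \ref{freeLemma}. For another frequency $k'$, the function $h_{k'}=(G_{k'}-G_k)*F$ is harmonic in $\R^2$. The sum $u+h_{k'}=G_{k'}*F$ lies in $V_\loc$, is $k'$-decaying, and satisfies $-(\Delta+q)(u+h_{k'})=f-qh_{k'}$. By uniqueness,
\[
S_{k'}f-S_kf=h_{k'}+S_{k'}(qh_{k'}).
\]
As $k'\to k$ we have $h_{k'}\to0$ in $C^\infty$, so continuity follows from \eqref{localBound}. If $k'=ke^{it}$, then $h_{k'}/t\to h$ in $C^\infty$ as $t\to0$. Divide the identity by $t$, and use \eqref{localBound} together with the continuity of $k'\mapsto S_{k'}(qh)$.
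\end{proof}

\begin{lemma}\label{averageLemma}
Let $\ell\in V^*$ be supported in $\overline\Omega$. Then $\norm{\omega_k^{\pm1}\ell}_{X_k^*}^2\le N_\ell(k)$ for a measurable function $N_\ell$ such that $\Av_RN_\ell\to0$ as $R\to\infty$.
\end{lemma}

\begin{proof}
If $v\in X_k^\hi$ has norm one, then $\norm{\omega_k^{\pm1}v}_V\le C$ and $\norm v_2\le C\tau^{-1}$. By \eqref{small}, the norm of $\omega_k^{\pm1}\ell$ on $X_k^\hi$ tends to zero uniformly as $\tau\to\infty$. By \eqref{symbol}, its squared norm on $X_k^\lo$ is at most
\[
\int_{\abs\xi\le(M+1)\tau}\frac{\abs{\hat\ell(\xi)}^2}{\abs\xi\,\abs{\xi\pm2\rho^\perp}}\,d\xi .
\]
We have $\Av_R\abs{\xi\pm2\rho^\perp}^{-1}\le C/R$ for all $\xi$, and $\ell=\chi\ell$. So the average of this integral is bounded by a constant times
\[
J_R(\ell)=\frac1R\int_{\abs\xi\le2(M+1)R}\frac{\abs{\widehat{\chi\ell}(\xi)}^2}{\abs\xi}\,d\xi .
\]

We claim that $J_R(\ell)\to0$ for every $\ell\in V^*$. By Lemma \ref{energyLemma}(a),
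\[
\abs{\pair{\chi\ell}f}\le C\norm\ell_{V^*}(\norm{\nabla f}_2+\norm f_\infty),\qquad f\in C_0^\infty .
\]
The Hahn--Banach theorem gives $\chi\ell=\dv F+m$, where $\norm F_2$ and the total variation of the measure $m$ are at most $C\norm\ell_{V^*}$. Thus $\abs{\widehat{\chi\ell}}\le\abs\xi\abs{\hat F}+C\norm\ell_{V^*}$, and so $J_R(\ell)\le C\norm\ell_{V^*}^2$ uniformly in $R$. The seminorms $J_R^{1/2}$ tend to zero on test functions, which are dense in $V^*$. This proves the claim.
\end{proof}

\begin{proof}[Proof of Theorem \ref{CGOThm}]
By Proposition \ref{greenProp}, the unique solution of the required form is
\begin{equation}\label{CGOformula}
u_k^\pm=e_k^\pm+S_k(qe_k^\pm).
\end{equation}
It is continuous in $k$ by Lemma \ref{resolventLemma} and \eqref{localBound}. We have $r_k^\pm=\omega_k^{\mp1}v$ with $v=(P_k-q)^{-1}(\omega_k^{\pm1}q)$, and $\norm v_k^2\le CN_q(k)$. Lemmas \ref{embeddingLemma} and \ref{energyLemma}(c) give $\norm{r_k^\pm}_4\le C\tau^{-1/2}\norm v_k$ and
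\[
\norm{\nabla r_k^\pm}_{L^{4/3}(K)}\le C\big(\tau\norm v_4+\norm{\nabla v^\lo}_4+\norm{v^\hi}_V\big)\le C\tau^{1/2}\norm v_k .
\]
Finally $\abs{\pair{qr_k^\pm}\eta}=\abs{\pair{\omega_k^{\mp1}\eta q}v}\le C(N_{\eta q}(k)+N_q(k))$. Now \eqref{remainder} follows from Lemma \ref{averageLemma}.
\end{proof}

\section{Proof of the uniqueness theorem}\label{proofSection}

We first prove identity \eqref{introIdentity} for one potential. Two more lemmas transfer it to a pair of potentials with the same data, and then we pass to the limit. An index $j\in\{1,2\}$ marks the objects that belong to $q_j$, and $\tau_0$ is taken large enough for both.

\begin{lemma}\label{circleLemma}
For $\tau\ge\tau_0$ and $f\in C_0^\infty$ we have, in $V_\loc$,
\[
\int_0^{2\pi}\big(u_k^+\pair f{u_{-k}^+}-u_k^-\pair f{u_{-k}^-}\big)\,d\theta=0,\qquad k=\tau e^{i\theta}.
\]
\end{lemma}

\begin{proof}
In Lemma \ref{resolventLemma}, formula \eqref{freeDerivative} gives
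\[
4\pi i\,h=e_k^+\pair F{e_{-k}^+}-e_k^-\pair F{e_{-k}^-}.
\]
By \eqref{symmetry} and \eqref{CGOformula},
\[
\pair F{e_{-k}^\pm}=\pair f{e_{-k}^\pm}+\pair{qe_{-k}^\pm}{S_kf}=\pair f{u_{-k}^\pm}.
\]
Using \eqref{CGOformula} again, we see that the integrand in the statement is $4\pi i\,\partial_\theta S_kf$. It is continuous, and $S_kf$ is periodic in $\theta$.
\end{proof}

\begin{lemma}\label{exteriorLemma}
If $\CD_{q_1}=\CD_{q_2}$, then $u_{1,k}^\pm=u_{2,k}^\pm$ in $U=\R^2\setminus\overline\Omega$.
\end{lemma}

\begin{proof}
Let $u=u_{2,k}^\pm$. There is $v\in V_1$ that solves $(\Delta+q_1)v=0$ in $\Omega$ and has the same Cauchy data as $\chi u\in V_2$. Put $h=1_U(u-v)$. Since the traces agree, $h\in W^{1,s}_\loc$ for every $s<2$.

We claim that $h\in V_{1,\loc}$ and $q_1h=0$. On $C_0^\infty(U)$ the norm of $V_1$ is equivalent to that of $H^1$. So it suffices to prove that $\zeta h\in H_0^1(U)$ for all $\zeta\in C_0^\infty(\R^2)$. This is immediate if $V_1=V_2=H^1$. In general, for $\varphi\in C_0^\infty(U)$ the harmonicity of $u$ in $U$ and the boundedness of the form of $q_1$ give
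\[
\Big|\int\nabla h\cdot\nabla\varphi\,\Big|=\Big|\int\nabla v\cdot\nabla\varphi\,\Big|\le C\norm v_{V_1}\norm\varphi_{H^1}.
\]
As $h\in L^2_\loc$, it follows that
\[
\Delta(\zeta h)=\zeta\Delta h+2\dv(h\nabla\zeta)-h\Delta\zeta\in H^{-1}(U).
\]
Using a partition of unity, we may assume that $\zeta h\in W_0^{1,s}(U')$ for all $s<2$, where $U'\subset U$ is a bounded simply connected Lipschitz domain. On such a domain $\Delta$ is injective on $W_0^{1,s}(U')$ when $s$ is close enough to $2$ \cite[Theorem 0.5]{JK}. Hence $\zeta h$ coincides with the $H_0^1(U')$ solution of the same Poisson equation. The claim follows.

Thus $\tilde u=v+h$ lies in $V_{1,\loc}$, equals $u$ in $U$, and satisfies $q_1\tilde u=q_1v$. For $\varphi\in C_0^\infty(\R^2)$,
\begin{align*}
\int\nabla\tilde u\cdot\nabla\varphi-\pair{q_1\tilde u}\varphi
&=\pair{\partial_\nu v}\varphi+\int_U\nabla u\cdot\nabla\varphi\\
&=\int\nabla u\cdot\nabla\varphi-\pair{q_2u}\varphi=0,
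\end{align*}
because the Neumann data agree. The uniqueness in Theorem \ref{CGOThm} gives $\tilde u=u_{1,k}^\pm$.
\end{proof}

\begin{lemma}\label{mixedLemma}
If $\CD_{q_1}=\CD_{q_2}$, then for $\tau\ge\tau_0$ and $\varphi\in C_0^\infty$,
\[
\int_0^{2\pi}\!\!\int\varphi\,\big((\partial u_{1,k}^+)\,u_{2,-k}^+-(\partial u_{1,k}^-)\,u_{2,-k}^-\big)\,dx\,d\theta=0 .
\]
\end{lemma}

\begin{proof}
For $f\in C_0^\infty$ consider
\[
w=\int_0^{2\pi}\big(u_{1,k}^+\pair f{u_{2,-k}^+}-u_{1,k}^-\pair f{u_{2,-k}^-}\big)\,d\theta\in V_{1,\loc}.
\]
It solves $(\Delta+q_1)w=0$ in $\R^2$. By Lemma \ref{exteriorLemma}, and Lemma \ref{circleLemma} applied to $q_2$, it vanishes outside $\overline\Omega$. In particular it is $k$-decaying, so $w=0$ by Proposition \ref{greenProp}. Apply $\partial$ to $w$. Since $f$ was arbitrary,
\[
\int_0^{2\pi}\big(\partial u_{1,k}^+(x)\,u_{2,-k}^+(y)-\partial u_{1,k}^-(x)\,u_{2,-k}^-(y)\big)\,d\theta=0
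\]
as a distribution in $(x,y)$. Test this against $\varphi(x)\kappa_n(x-y)$, where $\kappa_n$ is a standard mollifier. The factors in $x$ are bounded in $L^{4/3}_\loc$ and those in $y$ are bounded in $L^4_\loc$, uniformly in $\theta$. For each $\theta$ the mollified factors converge in $L^4_\loc$. Dominated convergence in $\theta$ finishes the proof.
\end{proof}

\begin{proof}[Proof of Theorem \ref{uniquenessThm}]
Fix $\eta\in C_0^\infty$ and write $r_1^\pm=r_{1,k}^\pm$ and $r_2^\pm=r_{2,-k}^\pm$. Take $\varphi=\db\eta$ in Lemma \ref{mixedLemma}. The exponentials cancel, and we find that
\[
I(k)=\int\db\eta\,\Big(k(1+r_1^+)(1+r_2^+)+(\partial r_1^+)(1+r_2^+)-(\partial r_1^-)(1+r_2^-)\Big)dx
\]
has mean zero on every circle $\abs k=\tau\ge\tau_0$.

Let $K=\supp\eta$. Let $d(k)$ be the sum of the four quantities averaged in \eqref{remainder} that correspond to $r_1^\pm$ and $r_2^\pm$. Then $\Av_Rd\to0$. We estimate the terms of $I(k)$ by their order in the remainders. The term of order zero is $k\int\db\eta=0$. By H\"older's inequality the terms of order two are $O(d)$. Of the terms of order one,
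\[
\int\db\eta\,\partial r_1^\pm=-\frac14\int r_1^\pm\Delta\eta=O(d^{1/2}).
\]
For the other two we use the equations
\[
(\Delta+4k\db)r_1^++q_1(1+r_1^+)=0,\qquad(\Delta-4k\db)r_2^++q_2(1+r_2^+)=0 .
\]
Tested against $\eta$, they read
\begin{align*}
4k\int r_1^+\db\eta&=\pair{q_1}\eta+\pair{q_1r_1^+}\eta+\int r_1^+\Delta\eta,\\
-4k\int r_2^+\db\eta&=\pair{q_2}\eta+\pair{q_2r_2^+}\eta+\int r_2^+\Delta\eta .
\end{align*}
Altogether $I(k)=\frac14\pair{q_1-q_2}\eta+O(d+d^{1/2})$. Apply $\Av_R$ and let $R\to\infty$. We obtain $\pair{q_1-q_2}\eta=0$ for every $\eta$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{classes}]
In case (ii), with $C_0$ large, $q$ is sectorial and $\norm\cdot_V$ is equivalent to the $H^1$ norm. So $q$ is admissible and $V=H^1$. An $H^1$ function that vanishes in $\Omega$ is a limit of test functions supported off $\overline\Omega$, so $qu$ depends only on $u|_\Omega$. Thus $\CD_q$ is the usual set of Cauchy data of $H^1(\Omega)$ solutions. The assertion about $\Lambda_q$ follows from the Fredholm alternative.

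Next we show that (i) implies (ii) with any $\beta>0$. Trudinger's inequality \cite{Tru} gives $c,C>0$ with $\int_\Omega e^{2c\abs u^2}\le C$ whenever $\norm u_{H^1}\le1$. For such $u$, the inequality $ab\le a\log(1+a)+e^b$ for $a,b\ge0$ yields
\[
c\int_{\abs q>N}\abs q\abs u^2\le\int_{\abs q>N}\abs q\log(1+\abs q)+C\,\abs{\{\abs q>N\}}^{1/2}.
\]
If $q\in L\log L$, the right side tends to zero as $N\to\infty$, and the rest of $q$ is bounded. If $q\in H^{-s}$ with $s<1$, use the Sobolev product estimate $\norm{\abs u^2}_{H^s}\le C\norm u_{H^1}^2$ and approximate $q$ in $H^{-s}$ by test functions.

Potentials of type (iii) are admissible by Lemma \ref{closableLemma} below. If $q\in L^1$ is real with positive part in $L\log L$, the previous paragraph shows that $-\Delta-q$ is bounded below.
\end{proof}

\section{Proof of the nonuniqueness theorem}

We build the potential of Theorem \ref{counterThm} from radial wells placed in disjoint discs. For a disc $B$ and $u\in H^1(B)$, let $m_Bu$ be the mean of $u$ over $\partial B$. Let $u^\circ$ be the radial part of $u$, obtained by averaging over concentric circles, and put $u^\perp=u-u^\circ$. This splitting is orthogonal for the Dirichlet integral and for every radial weight.

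\begin{lemma}\label{wellLemma}
Let $B$ be a disc of radius $s$ and let $T\ge5$. There are real radial functions $b_B$ and $w_B\in C^{1,1}(\overline B)$ with
\[
0\le b_B\le s^{-2}e^{2T},\qquad\int_Bb_B\le\frac{2\pi}{T-1},\qquad\int_B\abs{\nabla w_B}^2\le CT,\qquad w_B|_{\partial B}=1,
\]
such that for all $u\in H^1(B)$,
\begin{gather}
\int_B(\nabla w_B\cdot\nabla u-b_Bw_Bu)=2\pi\,m_Bu,\label{well1}\\
\int_Bb_B\abs{u^\perp}^2\le\frac12\int_B\abs{\nabla u^\perp}^2,\label{well2}\\
\int_Bb_B\abs{u-m_Bu}^2\le\frac{T+1/2}{T-1}\int_B\abs{\nabla u}^2.\label{well3}
\end{gather}
Every radial $H^1(B)$ solution of $(\Delta+b_B)u=0$ is a multiple of $w_B$.
\end{lemma}

\begin{proof}
By scaling we may take $B$ to be the unit disc. With $r=\abs x$ and $\epsilon=e^{-T}$ set
\[
w_B=\begin{cases}1+\log r,&r\ge\epsilon,\\ \frac12-T+\frac{r^2}{2\epsilon^2},&r<\epsilon,\end{cases}
\qquad b_B=-\frac{2}{\epsilon^2w_B}\,1_{\{r<\epsilon\}} .
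\]
Then $(\Delta+b_B)w_B=0$ and $\partial_rw_B=1$ on $\partial B$, which gives \eqref{well1}. We have $\int\abs{\nabla w_B}^2=2\pi(T+\frac14)$ and
\[
0\le b_B\le\frac2{(T-1)\epsilon^2}\,1_{\{r<\epsilon\}}\le\frac1{2r^2}.
\]
This gives the stated bounds, and \eqref{well2} follows from Wirtinger's inequality on circles. The Cauchy--Schwarz inequality gives
\[
\abs{u^\circ(r)-m_Bu}^2\le\frac{\log(1/r)}{2\pi}\int_B\abs{\nabla u^\circ}^2 .
\]
Since $\int_{r<\epsilon}\log(1/r)\,dx=\pi\epsilon^2(T+\frac12)$, we obtain \eqref{well3} for $u^\circ$. Adding \eqref{well2} gives it for $u$. Lastly, a radial solution $u$ is $C^1$ because $b_B$ is bounded. The Wronskian $r(u'w_B-uw_B')$ is constant and vanishes at $r=0$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{counterThm}]
After a translation and a dilation we may assume that $\{\abs x\le2\}\subset\Omega$. Let $D$ be the unit disc. For $n\ge1$ put
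\[
R_n=1+\frac1n,\qquad\delta_n=R_n-R_{n+1}=\frac1{n(n+1)},\qquad Y_n=\{R_{n+1}<\abs x<R_n\}.
\]
Cut $Y_n$ by rays into $4n(n+1)$ congruent cells. In each cell place a disc $B$ of radius $\delta_n/4$, centred at the middle radius and middle angle of the cell. Apply Lemma \ref{wellLemma} in these discs with $T=T_n=5e^{\sqrt n}$, and set $q=\sum_Bb_B$.

\emph{Integrability.} For $B\subset Y_n$ we have $\log(2+b_B)\le CT_n$. Hence
\[
\int q\log^\alpha(2+q)\le C\sum_nn^2T_n^{\alpha-1}<\infty,\qquad0\le\alpha<1,
\]
which is (a). The trace inequality gives $\abs{m_Bu}^2\int b_B\le Cn^4T_n^{-1}\norm u_{H^1(B)}^2$. With \eqref{well3} this shows that $\int b_B\abs u^2\le(1+o(1))\norm u_{H^1(B)}^2$ as $n\to\infty$. The discs are disjoint, and any finite number of wells form a bounded function. This proves (b).

\emph{An auxiliary problem.} Let $\mathcal H$ be the Hilbert space of those $v\in H^1(\Omega)$ that vanish in $D$ and satisfy $\sum_B\abs{m_Bv}^2<\infty$. Put $\mathcal H_0=\mathcal H\cap H_0^1(\Omega)$ and
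\[
a(v,\varphi)=\int_\Omega\nabla v\cdot\nabla\varphi+\sum_B\Big(2\pi\,m_Bv\,m_B\varphi-\int_Bb_Bv^\perp\varphi^\perp\Big).
\]
By \eqref{well2} this form is bounded on $\mathcal H$ and coercive on $\mathcal H_0$. Each $f\in H^{1/2}(\partial\Omega)$ has an extension that vanishes for $\abs x\le2$. So there is $v\in\mathcal H$ with trace $f$ such that $a(v,\cdot)=0$ on $\mathcal H_0$ and $\norm v_{\mathcal H}\le C\norm f_{H^{1/2}}$. Testing with radial functions in $H_0^1(B)$ shows that $v^\circ=m_Bv$ in each $B$.

\emph{Decay.} Let
\[
I_n=\int_{\abs x<R_n}\abs{\nabla v}^2+\sum_{B\subset\{\abs x<R_n\}}\abs{m_Bv}^2 .
\]
After rescaling, the cells are uniformly bi-Lipschitz to a square. The Poincar\'e and trace inequalities therefore give $\int_Q\abs{v-m_Bv}^2\le C\delta_n^2\int_Q\abs{\nabla v}^2$ on the cell $Q\subset Y_n$ that contains $B$. Summing over the cells,
\[
\int_{Y_n}\abs v^2\le C\delta_n^2(I_n-I_{n+1}).
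\]
Choose a smooth radial $\eta_n$ with $0\le\eta_n\le1$ and $\abs{\nabla\eta_n}\le C/\delta_n$, equal to $1$ for $\abs x\le R_{n+1}$ and to $0$ for $\abs x\ge R_{n+1}+\delta_n/4$. On each disc $B$ it is identically $0$ or $1$. From $a(v,\eta_n\bar v)=0$ and \eqref{well2} we get
\[
\tfrac12I_{n+1}\le C\delta_n^{-1}\norm v_{L^2(Y_n)}\norm{\nabla v}_{L^2(Y_n)}\le C(I_n-I_{n+1}).
\]
Hence $I_n\le Ce^{-cn}\norm f_{H^{1/2}}^2$ for some $c>0$.

\emph{Existence.} Define
\[
u=v+\sum_B(m_Bv)(w_B-1)1_B .
\]
The series converges in $H_0^1(\Omega)$, because its terms have disjoint supports and $\sum_nT_nI_n\le C\norm f_{H^{1/2}}^2$. So $u$ has trace $f$, vanishes in $D$ and obeys the bound in (c). In each $B$ we have $u=(m_Bv)w_B+v^\perp$. Thus \eqref{well1} gives
\[
\int_\Omega(\nabla u\cdot\nabla\varphi-qu\varphi)=a(v,\varphi)=0,\qquad\varphi\in C_0^\infty(\Omega\setminus\overline D).
\]
For general $\varphi\in C_0^\infty(\Omega)$ apply this to $(1-\eta_n)\varphi$. Since $\nabla\eta_n$ vanishes on the discs,
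\[
\Big|\int(1-\eta_n)(\nabla u\cdot\nabla\varphi-qu\varphi)\Big|=\Big|\int\varphi\,\nabla v\cdot\nabla\eta_n\Big|\le C\delta_n^{-1}I_n^{1/2}\to0 .
\]
As $u=0$ in $D$ and $qu\in L^1$ by (b), we conclude that $(\Delta+q)u=0$ in $\Omega$. Also $Wu=0$. So the same $u$ is a solution for every $W$, with the same Neumann data.

\emph{Uniqueness.} Let $u\in H_0^1(\Omega)$ solve $(\Delta+q+W)u=0$. In each $B$ its radial part is a solution too, so $u^\circ=(m_Bu)w_B$. By (b) we may test the equation with $\bar u$. Using \eqref{well1} and \eqref{well2},
\[
0\ge\int W\abs u^2\ge\int_{\Omega\setminus\bigcup B}\abs{\nabla u}^2+\sum_B\Big(2\pi\abs{m_Bu}^2+\frac12\int_B\abs{\nabla u^\perp}^2\Big).
\]
Hence $\nabla u=0$ almost everywhere, and $u=0$.
\end{proof}

\section{Appendix 1: The energy space}\label{energySection}

Here we prove Lemma \ref{energyLemma} and a criterion for closability. Both rest on writing the energy as a sum of squares. The argument by logarithmic derivatives is that of \cite{JMV}.

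\begin{lemma}\label{squaresLemma}
Let $q$ be sectorial. There are a real vector field $A\in L^2$ and a finite measure $\mu\ge0$ such that $\mu+\Re q\in L^1+H^{-1}$ and, with $\nabla_A=\nabla-A$,
\begin{equation}\label{squares}
C^{-1}\norm u_V^2\le\norm{\nabla_Au}_2^2+\int\abs u^2d\mu+\norm u_2^2\le C\norm u_V^2,\qquad u\in C_0^\infty .
\end{equation}
\end{lemma}

\begin{proof}
The distribution $\sigma=\Re q-C_0$ satisfies $\pair\sigma{\abs u^2}\le\norm{\nabla u}_2^2$. By translation invariance, so do its mollifications $\sigma_n=\sigma*\kappa_n$ with $\kappa_n\ge0$. Fix a disc $B\supset\overline\Omega$. The first Dirichlet eigenvalue of $-\Delta-\sigma_n$ in $B$ is nonnegative. If $\psi_n>0$ is its eigenfunction, then $A_n=\nabla\log\psi_n$ satisfies $\dv A_n+\abs{A_n}^2\le-\sigma_n$ in $B$. For real $\zeta\in C_0^\infty(B)$ this implies
\[
\tfrac12\int\zeta^2\abs{A_n}^2\le2\norm{\nabla\zeta}_2^2-\pair{\sigma_n}{\zeta^2}.
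\]
So a subsequence converges weakly in $L^2_\loc(B)$ to some $A_0$. By lower semicontinuity, $\dv A_0+\abs{A_0}^2\le-\sigma$ in $B$.

Take a real $\phi\in C_0^\infty(B)$ equal to $\pi/2$ near $\overline\Omega$, and put $A=A_0\sin^2\phi$. Then
\begin{align*}
\dv A+\abs A^2&=(\dv A_0+\abs{A_0}^2)\sin^2\phi+\abs{\nabla\phi}^2-\abs{\nabla\phi-A_0\sin\phi\cos\phi}^2\\
&\le g-\Re q,
\end{align*}
where $g=C_0\sin^2\phi+\abs{\nabla\phi}^2\in C_0^\infty$. Hence $\mu=g-\Re q-\dv A-\abs A^2$ is a nonnegative distribution with compact support, and so a finite measure. Expanding the square gives
\[
\norm u_V^2=\norm{\nabla_Au}_2^2+\int\abs u^2d\mu+\int(C_0-g)\abs u^2 .
\]
Since $\norm u_2\le\norm u_V$, this proves \eqref{squares}.
\end{proof}

\begin{proof}[Proof of Lemma \ref{energyLemma}]
For test functions, (a), (b) and (e) follow from \eqref{squares} and the identities
\[
\nabla_A(av)=a\nabla_Av+v\nabla a,\qquad u\nabla v-v\nabla u=u\nabla_Av-v\nabla_Au .
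\]
Then (a) and (b) extend by density.

Let $A^N=A\,1_{\{\abs A>N\}}$, so that $\norm{A^N}_2\to0$ as $N\to\infty$. For $u\in C_0^\infty$ we can write
\begin{equation}\label{gradientSplit}
\nabla u=F+A^Nu,\qquad\norm F_2\le C_N\norm u_V .
\end{equation}
Let $2<r<\infty$ and $1/s=1/2+1/r$. The operator $(1-\Delta)^{-1}\dv$ maps both $L^2$ and $L^s$ into $L^r$. From $u=(1-\Delta)^{-1}(u-\dv\nabla u)$ we obtain
\[
\norm u_r\le C_{r,N}\norm u_V+C_r\norm{A^N}_2\norm u_r .
\]
For large $N$ the last term can be absorbed. Then \eqref{gradientSplit} bounds $\nabla u$ in $L^2+L^s$. This proves (c), and \eqref{gradientSplit} extends to $V$.

For (d), apply \eqref{gradientSplit} to $v$ and use $L^{4/3}\subset\dot H^{-1/2}$:
\[
\norm v_{\dot H^{1/2}}\le\lambda^{-1/2}\norm F_2+C\norm{A^N}_2\norm v_4 .
\]
The right side is finite by (c), and $\norm v_4\le C\norm v_{\dot H^{1/2}}$. Fixing $N$ large, independently of $\lambda$, gives $\norm v_{\dot H^{1/2}}\le C\lambda^{-1/2}\norm v_V$. Since also $\norm v_2\le\lambda^{-1/2}\norm v_{\dot H^{1/2}}$, both bounds follow.
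\end{proof}

\begin{lemma}\label{closableLemma}
A sectorial potential in $L^1+H^{-1}$ is admissible.
\end{lemma}

\begin{proof}
Let $u_n\in C_0^\infty$ be Cauchy in $\norm\cdot_V$ and tend to zero in $L^2$. We may assume that the $u_n$ are real. The sequence $\nabla_Au_n$ converges in $L^2$ and tends to zero in $\mathscr D'$, so its limit is zero. Put $t_n=u_n^2/(1+u_n^2)\in C_0^\infty$. Then
\[
0\le t_n\le\min(1,\abs{u_n}),\qquad\abs{\nabla t_n}\le\abs{\nabla_Au_n}+2\abs At_n .
\]
So $t_n\to0$ boundedly in Lebesgue measure and, by dominated convergence, in $H^1$. Since $\mu\in L^1+H^{-1}$, we get $\int t_n\,d\mu\to0$. Thus $u_n\to0$ in $\mu$-measure. As $u_n$ is Cauchy in $L^2(\mu)$, it tends to zero there too. By \eqref{squares}, $\norm{u_n}_V\to0$.
\end{proof}

\section{Appendix 2: Faddeev's fundamental solution}\label{faddeevSection}

\begin{proof}[Proof of Lemma \ref{freeLemma}]
Let $h$ be $k$-decaying and harmonic in $\R^2$. Then $v=e^{-\rho\cdot x}h\in L^4$ and $p_k\hat v=0$, so $\hat v$ is supported at $\pm\rho^\perp$. Hence $v=\omega_kQ_++\omega_k^{-1}Q_-$ with polynomials $Q_\pm$. Each summand is the convolution of $v$ with a Schwartz function, so it lies in $L^4$. Therefore $Q_\pm=0$.

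The exponential integral satisfies
\[
\mathrm E_1(\zeta)=-\gamma-\log\zeta-\sum_{n\ge1}\frac{(-\zeta)^n}{n\,n!},
\]
where $\gamma$ is Euler's constant, and $\abs{\mathrm E_1(\zeta)}\le C\abs{e^{-\zeta}/\zeta}$ for $\abs\zeta\ge1$, $\abs{\arg\zeta}\le\pi$ \cite[5.1.11 and 5.1.51]{AS}. Define
\[
G_k(z)=\frac1{2\pi}\Re\mathrm E_1(-kz)=-\frac1{2\pi}\Big(\gamma+\log\abs{kz}+\Re\sum_{n\ge1}\frac{(kz)^n}{n\,n!}\Big).
\]
The series shows that $-\Delta G_k=\delta_0$ and gives the smoothness assertion. It also gives $\partial_\theta G_k=-\frac1{2\pi}\Re\big(i(e^{kz}-1)\big)$, which is \eqref{freeDerivative}. For fixed $k$ we have $G_k=O(\abs{e^{kz}}/\abs z)$ at infinity. Interior estimates for harmonic functions give the same bound for every derivative of $G_k$. Hence $e^{-\rho\cdot x}(G_k*F)=O(1/\abs z)$ when $F$ has compact support, and this is in $L^4$ near infinity.
\end{proof}

\begin{thebibliography}{99}

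\bibitem{AS} M. Abramowitz and I. A. Stegun, \emph{Handbook of Mathematical Functions}, National Bureau of Standards, 1964.

\bibitem{AGHH} S. Albeverio, F. Gesztesy, R. H{\o}egh-Krohn and H. Holden, \emph{Solvable Models in Quantum Mechanics}, Springer, 1988.

\bibitem{AP} K. Astala and L. P\"aiv\"arinta, Calder\'on's inverse conductivity problem in the plane, \emph{Ann. of Math.} 163 (2006), 265--299.

\bibitem{BIY} E. Bl{\aa}sten, O. Yu. Imanuvilov and M. Yamamoto, Stability and uniqueness for a two-dimensional inverse boundary value problem for less regular potentials, \emph{Inverse Probl. Imaging} 9 (2015), 709--723.

\bibitem{BTW} E. Bl{\aa}sten, L. Tzou and J.-N. Wang, Uniqueness for the inverse boundary value problem with singular potentials in 2D, \emph{Math. Z.} 295 (2020), 1521--1535.

\bibitem{Buk} A. L. Bukhgeim, Recovering a potential from Cauchy data in the two-dimensional case, \emph{J. Inverse Ill-Posed Probl.} 16 (2008), 19--33.

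\bibitem{CW} C. I. C\^arstea and J.-N. Wang, Uniqueness for the inverse Schr\"odinger problem in the plane with $L^p$ potentials, $p>1$, arXiv:2609.28046.

\bibitem{DJKM} E. Date, M. Jimbo, M. Kashiwara and T. Miwa, Transformation groups for soliton equations IV. A new hierarchy of soliton equations of KP-type, \emph{Physica D} 4 (1982), 343--365.

\bibitem{Fei} A. Feizmohammadi, The planar Calder\'on problem for $L^p$ potentials, arXiv:2609.28047.

\bibitem{GLU} A. Greenleaf, M. Lassas and G. Uhlmann, The Calder\'on problem for conormal potentials I: Global uniqueness and reconstruction, \emph{Comm. Pure Appl. Math.} 56 (2003), 328--352.

\bibitem{HT} B. Haberman and D. Tataru, Uniqueness in Calder\'on's problem with Lipschitz conductivities, \emph{Duke Math. J.} 162 (2013), 497--516.

\bibitem{IY} O. Yu. Imanuvilov and M. Yamamoto, Inverse boundary value problem for linear Schr\"odinger equation in two dimensions, arXiv:1208.3775.

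\bibitem{JMV} B. J. Jaye, V. G. Maz'ya and I. E. Verbitsky, Existence and regularity of positive solutions of elliptic equations of Schr\"odinger type, \emph{J. Anal. Math.} 118 (2012), 577--621.

\bibitem{JK} D. Jerison and C. E. Kenig, The inhomogeneous Dirichlet problem in Lipschitz domains, \emph{J. Funct. Anal.} 130 (1995), 161--219.

\bibitem{Kato} T. Kato, \emph{Perturbation Theory for Linear Operators}, 2nd ed., Springer, 1976.

\bibitem{KN} C. E. Kenig and N. Nadirashvili, A counterexample in unique continuation, \emph{Math. Res. Lett.} 7 (2000), 625--630.

\bibitem{Nac} A. I. Nachman, Global uniqueness for a two-dimensional inverse boundary value problem, \emph{Ann. of Math.} 143 (1996), 71--96.

\bibitem{NRT} A. Nachman, I. Regev and D. Tataru, A nonlinear Plancherel theorem with applications to global well-posedness for the defocusing Davey--Stewartson equation and to the inverse boundary value problem of Calder\'on, \emph{Invent. Math.} 220 (2020), 395--451.

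\bibitem{Tru} N. S. Trudinger, On imbeddings into Orlicz spaces and some applications, \emph{J. Math. Mech.} 17 (1967), 473--483.

\end{thebibliography}

\end{document}
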